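\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\floor}[1]{\lfloor #1\rfloor}
\newcommand{\ceil}[1]{\lceil #1\rceil}
\newcommand{\eps}{\varepsilon}

\title{Monotone Paths in Sparse Edge-Ordered Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f(G)$ be the \emph{altitude} of a graph $G$: the greatest length of an increasing path that is guaranteed no matter how the edges of $G$ are ordered. We ask when $f(G)$ is comparable to the average degree $d$. We prove that $f(G)\ge c_t d/\lg^* d$ whenever $G$ has no $K_{t,t}$, and that the iterated logarithm can be dropped for subgraphs of hypercubes and under a mild local sparsity condition. Thus $f(Q_d)=\Theta(d)$, although the conjecture $f(Q_d)=d$ turns out to fail for every $d\ge4$. In contrast, every $n$-vertex graph with maximum degree $\Delta=n^{1-o(1)}$ has altitude $o(\Delta)$. It follows that the random graph $G(n,p)$, with $np\to\infty$, has altitude $\Omega(np)$ exactly when $p\le n^{-\Omega(1)}$.
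\end{abstract}

\section{Introduction}

An \emph{edge-ordering} of a graph assigns distinct real labels to its edges, and we identify each edge with its label. A path or trail is \emph{monotone} if its edges increase from one end to the other. The \emph{altitude} $f(G)$ is the minimum, over all edge-orderings of $G$, of the number of edges in a longest monotone path. We write $\lg$ for the binary logarithm, set $\lg^{(0)}x=x$ and $\lg^{(j+1)}x=\max\{1,\lg\lg^{(j)}x\}$, and let $\lg^*x$ be the least $j$ with $\lg^{(j)}x=1$.

The problem of estimating $f(K_n)$ goes back to Chv\'atal and Koml\'os~\cite{CK} in 1971. Two years later, Graham and Kleitman~\cite{GK} showed that $f(K_n)=\Omega(\sqrt n)$. In 1984, Calderbank, Chung, and Sturtevant~\cite{CCS} gave the upper bound $(\frac12+o(1))n$. Milans~\cite{M} raised the lower bound to $\Omega((n/\lg n)^{2/3})$ by introducing height tables. Buci\'c, Kwan, Pokrovskiy, Sudakov, Tran, and Wagner~\cite{B} developed this method to reach $n^{1-o(1)}$, and they describe a linear bound as the prevailing conjecture.

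For a general graph $G$, the natural benchmark is the average degree $d$. Graham and Kleitman proved that every edge-ordering of $G$ has a monotone \emph{trail} of length at least $d$, and Friedgut's pedestrian argument~\cite{W} gives a short proof. On the other hand, listing the color classes of a proper edge-coloring one after another shows that $f(G)\le\Delta(G)+1$. The basic question is therefore how much is lost when vertices may not repeat. R\"odl~\cite{R} proved that $f(G)\ge(1-o(1))\sqrt d$, and the bound in~\cite{B} for $n$-vertex graphs is $f(G)\ge d/2^{O(\sqrt{\lg d\,\lg\lg n})}$.

Linear bounds have been known only when short paths have very few chords. Alon~\cite{A} observed that $f(G)\ge d$ when the girth is at least $d+1$. De Silva, Molla, Pfender, Retter, and Tait~\cite{D} obtained a path of length $k$ when all sets of $k$ vertices span fewer than about $d/2$ edges. They used this to determine $f(G(n,p))$ within a factor of roughly $\lg n$ for $p$ up to roughly $n^{-1/2}$, and a linear bound for sufficiently sparse random graphs is given in~\cite{B}. Counting chords cannot give a linear bound once $p\gg n^{-1/2}$, since a set of $cnp$ vertices then spans far more than $np$ edges. For the $d$-dimensional hypercube, the authors of~\cite{D} proved $f(Q_d)\ge d/\lg d$ and recorded the following as open.

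\begin{conjecture}[see~\cite{D}]\label{conj:cube}
$f(Q_d)=d$.
\end{conjecture}

In this paper, we show that, up to a factor of $\lg^*d$, large complete bipartite subgraphs are the only reason that the altitude can fall below the average degree. Our main result, Theorem~\ref{thm:main}, implies that
\[ f(G)\ge c_t\,\frac{d}{\lg^* d} \]
for every $K_{t,t}$-free graph $G$ of average degree $d\ge2$, with no restriction on the order or maximum degree of $G$. It gives $f(G)=\Omega(d)$ if in addition, for some fixed $j$, all subgraphs on at most $\lg^{(j)}d$ vertices have bounded average degree. For example, girth greater than $\lg\lg\lg d$ suffices for a linear bound. We also obtain $f(G(n,p))=\Omega(np)$ for all $p\le n^{-\eps}$ with $np\to\infty$. By a separate argument, every subgraph of a hypercube has altitude at least a constant times its average degree (Theorem~\ref{thm:cube}). Hence $f(Q_d)=\Theta(d)$, but Conjecture~\ref{conj:cube} is false, since $f(Q_d)\le\ceil{3d/4}$.

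Section~\ref{sec:dense} shows that some sparsity is necessary. We prove that $f(K_{r,r})=O(r/\lg\lg r)$ for infinitely many $r$, and deduce that $f(G)=o(\Delta(G))$ for all $n$-vertex graphs with $\Delta(G)=n^{1-o(1)}$. This includes $K_n$, so the linear conjecture fails there. It also includes $G(n,p)$ for $p=n^{-o(1)}$, so our range of $p$ is best possible. We do not determine the order of $f(K_n)$, nor do we know whether the factor $\lg^*d$ is needed.

The proof of Theorem~\ref{thm:main} follows the plan of Milans~\cite{M}: find a path, delete it, and bound the damage to the height table. As in~\cite{B}, the path is found recursively within a band of rows. There are two new ingredients. Most edges leading to deleted vertices are kept in the table as loops, which cannot be traversed but prevent the table from changing. The few remaining edges are removed, and a potential function shows that the resulting damage depends only logarithmically on their total number.

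\section{Height Tables with Loops}\label{sec:table}

A \emph{looped graph} is a finite simple graph together with any finite number of loops at each vertex. Its edges, including the loops, have distinct real labels, and its vertices are linearly ordered.

Given a looped graph $H$, give each vertex a counter, initially $0$, and process the edges from largest to smallest. Each edge is \emph{claimed} by the endpoint whose counter is smaller, with ties going to the smaller vertex. A loop is claimed by its only endpoint. The counter of the claiming vertex increases by $1$, and its new value is the \emph{row} of the edge. For graphs without loops, this is another way to fill in the height table of~\cite{M}.

A \emph{position} is a pair $(v,\tau)$, where $v$ is a vertex and $\tau$ is a real number. Its \emph{height} $h_H(v,\tau)$ is the number of edges larger than $\tau$ that $v$ claims. A \emph{path from $(v,\tau)$} is an increasing path that starts at $v$ and uses only non-loop edges larger than $\tau$. The claiming rule gives the following:
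\begin{equation}\label{eq:row}
\text{if $e$ is in row $i$, then $h_H(u,e)\ge i-1$ for each endpoint $u$ of $e$.}
\end{equation}

For integers $0\le a<b$, the \emph{band} $H(a,b]$ is the spanning subgraph of $H$ formed by the edges in rows $a+1,\ldots,b$.

\begin{lemma}\label{lem:band}
Each edge of $H(a,b]$ is claimed by the same vertex as in $H$, and its row decreases by $a$. In particular, a position of height at least $b$ in $H$ has height $b-a$ in $H(a,b]$.
\end{lemma}
\begin{proof}
We show by induction that a vertex whose counter in $H$ is $x$ has counter $\min\{\max\{x,a\},b\}-a$ in the band. Edges outside the band do not change this quantity, and loops cause no difficulty. Suppose that $v$ claims $vu$ in row $i$ of $H$, where $a<i\le b$. Just before this, the counters of $v$ and $u$ in $H$ are $i-1$ and some $x\ge i-1$. In the band they are $i-1-a$ and $\min\{x,b\}-a$. These are equal if $x=i-1$, and the first is smaller otherwise. So $v$ claims the edge in the band as well.
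\end{proof}

Short paths can be found greedily. The next lemma is a height table version of the chord counting in~\cite{D}.

\begin{lemma}\label{lem:greedy}
Suppose that each vertex of $H$ has at most $q$ loops and that each set of at most $k$ vertices spans at most $m$ non-loop edges. Then there is a path of length $k$ from every position of height at least $(q+1)k+m$.
\end{lemma}
\begin{proof}
Start at the given position and work down through the rows, beginning with the row equal to its height. In each row, examine the edge claimed by the current vertex. Traverse it if it leads to an unvisited vertex, and skip it otherwise. By~\eqref{eq:row}, there is an edge to examine in every row, and the examined edges increase. Until the $k$th step is made, at most $k$ vertices have been visited, and each skipped edge is a loop at one of them or joins two of them. So at most $qk+m$ edges are skipped, and the $k$th step is made before the rows run out.
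\end{proof}

\section{Deleting Vertices}\label{sec:drop}

Let $H$ be a looped graph and let $S\subseteq V(H)$. A \emph{reduction} of $H$ by $S$ is a looped graph $H'$ on $V(H)\setminus S$ obtained as follows. Edges with no endpoint in $S$ are kept. Edges claimed by vertices of $S$ are deleted. Every other edge joins a vertex $v\notin S$ to $S$ and is claimed by $v$. It is either replaced by a loop at $v$ with the same label, or deleted. In the second case we call it a \emph{hole at $v$}.

Only the holes can lower heights. Milans~\cite{M} followed the motion of holes with a token game. We use a potential function instead, which lets us take advantage of having few holes at each vertex and few rows. Write $x_+=\max\{x,0\}$.

\begin{lemma}\label{lem:drop}
Let $s,\sigma,M\ge1$, and suppose that all edges of $H$ lie in the first $s$ rows. Let $H'$ be a reduction of $H$ with at most $\sigma$ holes at each vertex and at most $M$ holes in total. Then every position of $H'$ satisfies
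\[ h_{H'}(v,\tau)\ge h_H(v,\tau)-3\sqrt{s\sigma}\,\lg(2M). \]
\end{lemma}
\begin{proof}
Process $H$ and $H'$ simultaneously. For $v\in V(H')$, let $h(v)$ and $h'(v)$ be its current counters in $H$ and $H'$, and let $D(v)=h(v)-h'(v)$ be its \emph{drop}. Edges claimed by vertices of $S$ change none of these numbers. When a vertex $v\notin S$ claims an edge $e$ in $H$, one of three things happens.
\begin{enumerate}
\item[(i)] In $H'$, the vertex $v$ claims $e$ or the loop that replaced it. No drop changes.
\item[(ii)] The edge $e$ is a hole. Then $D(v)$ increases by $1$.
\item[(iii)] We have $e=vu$, and $u$ claims $e$ in $H'$. Then $D(v)$ increases by $1$ and $D(u)$ decreases by $1$.
\end{enumerate}
Just before an event of type (iii), we have $h(v)\le h(u)$ and $h'(u)\le h'(v)$. One of these is strict, since ties are broken in the same way in both graphs. Thus $D(u)\ge D(v)+1$ at that moment.

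For an integer $k\ge0$, define
\[ \Psi_k=\sum_{v\in V(H')}\ \sum_{i=h'(v)}^{h(v)-k-1}(s-i). \]
The inner sum has $(D(v)-k)_+$ terms, all positive. Suppose that $v\notin S$ claims $e$ in $H$, and evaluate all counters just before this. We claim that $\Psi_k$ changes by at most $-(D(v)-k)_+$, plus an extra $s$ if $e$ is a hole and $D(v)\ge k$.

If $D(v)<k$, then the sum for $v$ stays empty and no other sum increases. So assume that $D(v)\ge k$. In case (i), each of the $D(v)-k$ terms for $v$ decreases by $1$. In case (ii), the sum for $v$ gains the term $s-(h(v)-k)$, which is at most $s-(D(v)-k)$. In case (iii), the sum for $v$ gains this same term. Since $D(u)\ge k+1$, the sum for $u$ loses the term $s-h'(u)$. The net change is
\[ h'(u)-h(v)+k\le h'(v)-h(v)+k=-(D(v)-k). \]
This proves the claim.

Let $n_k$ be the number of vertices whose drop exceeds $k$ at some time. A hole at $v$ that occurs while $D(v)\ge k$ makes the drop of $v$ exceed $k$, so there are at most $\min\{M,\sigma n_k\}$ such holes. Let $L=\ceil{2\sqrt{s\sigma}}$. A vertex counted by $n_{k+L}$ claims edges in $H$ at moments when its drop is $k+1,\ldots,k+L$, and these contribute a decrease of at least $L^2/2$ to $\Psi_k$. Since $\Psi_k$ starts at $0$ and is never negative,
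\[ n_{k+L}\cdot L^2/2\le s\min\{M,\sigma n_k\}. \]
Hence $n_L\le M/2$, and $n_{k+L}\le n_k/2$ for all $k$. It follows that $n_{jL}\le M/2^j<1$ for $j=\floor{\lg M}+1$. So no drop ever exceeds $jL$, which is at most $3\sqrt{s\sigma}\lg(2M)$.
\end{proof}

\section{Graphs without a Complete Bipartite Subgraph}\label{sec:main}

In this section, $t\ge2$ is fixed and $G$ is an edge-ordered $K_{t,t}$-free graph with a fixed ordering of its vertices. Neighbors are always taken in $G$. We let $k_0$ be a constant that is sufficiently large in terms of $t$. We begin with the standard count of K\H{o}v\'ari, S\'os, and Tur\'an~\cite{KST}.

\begin{lemma}\label{lem:kst}
If $X\subseteq V(G)$ and $\sigma\ge t$, then at most $(t|X|/\sigma)^t$ vertices have at least $\sigma$ neighbors in $X$.
\end{lemma}
\begin{proof}
Each such vertex is a common neighbor of at least $(\sigma/t)^t$ of the $t$-subsets of $X$. Each $t$-subset has at most $t-1$ common neighbors, and $(t-1)\binom{|X|}{t}\le|X|^t$.
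\end{proof}

In the next definition, $Z$ represents a set of recently deleted vertices, and $q$ is an allowance for loops left by earlier deletions.

\begin{definition}
For an integer $q\ge0$ and a set $Z\subseteq V(G)$, a \emph{$(q,Z)$-graph} is a looped graph obtained from a subgraph of $G-Z$ by adding at most $q+\min\{t,|N(v)\cap Z|\}$ loops at each vertex $v$. Let $R(k,q,z)$ be the least integer $s\ge k$ such that, in every $(q,Z)$-graph with $|Z|\le z$, there is a path of length $k$ from every position of height at least $s$.
\end{definition}

By Lemma~\ref{lem:greedy}, $R(k,q,z)$ is finite. Every band of a $(q,Z)$-graph is a $(q,Z)$-graph. Also, every $(q,Z)$-graph is a $(q+t,\emptyset)$-graph, so
\begin{equation}\label{eq:reset}
R(k,q,z)\le R(k,q+t,0).
\end{equation}

The next lemma joins two paths at almost no cost. It allows $Z$ to be exponentially large in a power of $k$.

\begin{lemma}\label{lem:double}
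Let $k\ge k_0$ and $k'=\ceil{k/2+k^{2/3}}$. If $\lg(z+k)\le k^{1/(16t)}$, then
\[ \frac{R(k,q,z)}{k}\le\left(1+k^{-1/(9t)}\right)\frac{R(k',q,z+k)}{k'}. \]
\end{lemma}
\begin{proof}
Let $r=R(k',q,z+k)$, let $g=\floor{rk^{-1/(8t)}}$, and let $\sigma=k^{1-1/(2t)}$. Note that $r\ge k/2$ and $\sigma\ge k^{2/3}$. We show that $R(k,q,z)\le2r+g$. This suffices, since $2k'\le(1+3k^{-1/3})k$ and
\[ (1+k^{-1/(8t)})(1+3k^{-1/3})\le1+k^{-1/(9t)}. \]

Let $H$ be a $(q,Z)$-graph with $|Z|\le z$, and let $(v,\tau)$ have height at least $2r+g$. By Lemma~\ref{lem:band}, there is a path $P$ of length $k'$ from $(v,\tau)$ in the band $H(r+g,2r+g]$. Let $B$ be the set of vertices of $H$ with at least $\sigma$ neighbors on $P$. Since $P$ has at most $k$ vertices, Lemma~\ref{lem:kst} gives $|B|\le t^t\sqrt k\le k^{2/3}$.

Let $v'$ be the last vertex of $P$ outside $B$, and let $P'$ be the part of $P$ from $v$ to $v'$. The length of $P'$ is at least $k'-|B|\ge k/2$. Let $e$ be its last edge. By~\eqref{eq:row} and Lemma~\ref{lem:band}, the position $(v',e)$ has height $r+g$ in the band $H_0=H(0,r+g]$.

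Let $S=(V(P')\setminus\{v'\})\cup B$ and $Z'=Z\cup S$. Then $v'\notin S$, the sets $S$ and $Z$ are disjoint, and $|S|\le k'+k^{2/3}\le k$. We form a reduction $H'$ of $H_0$ by $S$. Consider a vertex $u\notin S$ and the edges to $S$ that it claims in $H_0$. If $u$ has at most $t$ neighbors in $Z'$, we turn these edges into loops. Otherwise we make them holes. In the first case, $u$ ends with at most
\[ q+|N(u)\cap Z|+|N(u)\cap S|=q+\min\{t,|N(u)\cap Z'|\} \]
loops. In the second case, it still has at most $q+t$ loops. Hence $H'$ is a $(q,Z')$-graph, and $|Z'|\le z+k$.

No vertex of $H'$ is in $B$, so each has at most $\sigma+|B|\le2\sigma\le k$ holes. By Lemma~\ref{lem:kst}, at most $(z+k)^t$ vertices have any holes. The number of holes is therefore at most $M=(z+k)^{t+1}$, and $\lg(2M)\le(t+2)k^{1/(16t)}$. The edges of $H_0$ lie in the first $2r$ rows, and $\sigma\le2rk^{-1/(2t)}$. By Lemma~\ref{lem:drop}, passing from $H_0$ to $H'$ lowers the height of $(v',e)$ by at most
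\[ 3\sqrt{2r\cdot2\sigma}\,(t+2)k^{1/(16t)}\le9(t+2)\,rk^{-3/(16t)}\le rk^{-1/(8t)}. \]
Heights are integers, so $h_{H'}(v',e)\ge r$. Thus there is a path of length $k'$ from $(v',e)$ in $H'$. It meets $P'$ only at $v'$, and together they form a path from $(v,\tau)$ in $H$ of length at least $k$.
\end{proof}

We iterate Lemma~\ref{lem:double}, using~\eqref{eq:reset} whenever its hypothesis fails. This happens very rarely.

\begin{theorem}\label{thm:main}
For each $t\ge2$ there exists $c_t>0$ such that the following holds. Let $G$ be a $K_{t,t}$-free graph with average degree $d\ge2$, let $j$ be a positive integer, and let $\alpha\ge0$. If every set $X$ of at most $\lg^{(j)}d$ vertices spans at most $\alpha|X|$ edges, then
\[ f(G)\ge\frac{c_t\,d}{j+\alpha}. \]
In particular, every $K_{t,t}$-free graph with average degree $d\ge2$ satisfies $f(G)\ge c_td/\lg^*d$.
\end{theorem}
\begin{proof}
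The last assertion is the case $j=\lg^*d$ and $\alpha=0$. For the first, fix an edge-ordering of $G$. We prove that
\begin{equation}\label{eq:goal}
R(K,0,0)\le C(j+\alpha)K\qquad\text{for all integers $1\le K\le d$,}
\end{equation}
where $C\ge1$ depends only on $t$.

Let $k_1=\max\{k_0,\lg^{(j)}d\}$. Start with the triple $(k,q,z)=(K,0,0)$, and repeat the following as long as $k>k_1$. If $\lg(z+k)\le k^{1/(16t)}$, replace the triple by $(k',q,z+k)$ as in Lemma~\ref{lem:double}, and call this a \emph{halving}. Otherwise replace it by $(k,q+t,0)$, and call this a \emph{reset}. Since $\lg k\le k^{1/(16t)}$ for $k\ge k_0$, each reset is followed by a halving. Since $k'\le3k/4$, the process ends.

We bound the number of resets. Let $K_0=K$, and let $K_i$ be the value of $k$ at the $i$th reset. While exactly $i$ resets have been made, we have $z+k\le K_i\sum_{m\ge0}(3/4)^m=4K_i$. Therefore $K_{i+1}<\phi(K_i)$, where $\phi(x)=(\lg4x)^{16t}$. The function $\phi$ is increasing, and $\phi(\phi(x))\le\lg x$ for $x\ge k_0$. Hence $K_{i+2}\le\lg K_i$. A $(2j)$th reset would give $K_{2j}\le\lg^{(j)}d\le k_1$, but resets occur only when $k>k_1$. So there are fewer than $2j$ resets.

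For the final triple $(k,q,z)$, we therefore have $q+t\le2jt$. Since $k\le k_1$, every set of at most $k$ vertices spans at most $(\alpha+k_0)k$ edges of $G$. Lemma~\ref{lem:greedy} gives
\[ R(k,q,z)/k\le2jt+1+\alpha+k_0. \]
Now trace the process backward. By~\eqref{eq:reset}, undoing a reset does not increase the ratio $R(k,q,z)/k$. By Lemma~\ref{lem:double}, undoing a halving multiplies it by at most $1+k^{-1/(9t)}$. The values of $k$ at the halvings decrease geometrically, so the product of these factors is at most $\exp\bigl(\sum_{m\ge0}(3/4)^{m/(9t)}\bigr)$. This proves~\eqref{eq:goal}.

The graph $G$ is itself a $(0,\emptyset)$-graph. Its final counters sum to $|E(G)|$, so some position has height at least $d/2$. Let $K=\floor{d/(2C(j+\alpha))}$. If $K\ge1$, then~\eqref{eq:goal} gives a monotone path of length $K$. If $K=0$, we take a single edge. In either case the length is at least $d/(4C(j+\alpha))$.
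\end{proof}

With $t=2$ and $\alpha=1$, we see that a graph whose girth exceeds $\max\{4,\lg^{(j)}d\}$ has altitude $\Omega(d/j)$. For random graphs we obtain the following.

\begin{corollary}\label{cor:sparse}
For each $\eps>0$ there exists $c>0$ such that, if $np\to\infty$ and $p\le n^{-\eps}$, then $f(G(n,p))\ge cnp$ with probability tending to $1$.
\end{corollary}
\begin{proof}
Fix an integer $t\ge\max\{2,3/\eps\}$, so that $p^t\le n^{-3}$. The expected number of copies of $K_{t,t}$ is at most $n^{2t}p^{t^2}\le n^{-t}$. The probability that some set of $x\le\lg n$ vertices spans more than $tx$ edges is at most
\[ \sum_{1\le x\le\lg n}n^x(x^2p)^{tx}\le\sum_{x\ge1}\left(n^{-2}(\lg n)^{2t}\right)^x=o(1). \]
The average degree is $(1+o(1))np$ with probability tending to $1$. Apply Theorem~\ref{thm:main} with $j=1$ and $\alpha=t$.
\end{proof}

\section{Hypercubes}\label{sec:cube}

The hypercube has no $K_{3,3}$, so Theorem~\ref{thm:main} gives $f(Q_d)=\Omega(d/\lg^*d)$. To remove the last factor, we use the \emph{direction} of an edge, which is the coordinate in which its endpoints differ. A closed trail uses each direction an even number of times. We arrange that most segments of a pedestrian's trail use some direction exactly once. The pattern for doing so is the ruler sequence, familiar from the reflected Gray code, and the pedestrians are a variant of Friedgut's~\cite{W}.

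\begin{theorem}\label{thm:cube}
There exists $c>0$ such that $f(G)\ge cd$ whenever $G$ is a subgraph of a hypercube and has average degree $d$.
\end{theorem}
\begin{proof}
We may assume that $d>0$. After passing to a subgraph, $G$ has minimum degree $\delta\ge d/2$. Fix an edge-ordering. For $j\ge0$, let
\[ p_j=\frac1{(j+1)(j+2)},\qquad D_j=\frac{100}{p_j^2},\qquad\ell_j=\frac{100}{p_j^3}. \]
Then $\sum_jp_j=1$, the numbers $D_j$ and $\ell_j$ are integers, and $C=\sum_j2^{-j-1}\ell_j$ is finite. If $\delta<8C$, a single edge is long enough. Otherwise, let $J\ge1$ be the largest integer with $C2^J\le\delta/4$. It suffices to find a monotone path of length at least $2^J/4$. Let $L=\sum_{j<J}2^{J-j-1}\ell_j$, and note that $L\le\delta/4$.

\emph{States and matchings.} List the edges at $v$ in increasing order as $e_v(1),\ldots,e_v(\deg v)$, and read the indices modulo $\deg v$. A \emph{state} is a pair $(v,x)$ with $x\in\mathbb Z_{\deg v}$. It represents standing at $v$ just after the edge $e_v(x)$ has gone by. Let $\Omega$ be the set of states.

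Independently assign each direction to \emph{class} $j$ with probability $p_j$, and give each edge the class of its direction. For $j<J$, define a multigraph $\Gamma_j$ on $\Omega$ as follows. For each edge $uv=e_u(x)=e_v(y)$ of class $j$ and each $a\in\{1,\ldots,\ell_j\}$, join $(u,x-a)$ to $(v,y-a)$ by an edge with \emph{delay} $a$. Since $G$ is bipartite, so is $\Gamma_j$.

The degree of $(v,z)$ in $\Gamma_j$ is the number of edges of class $j$ among $e_v(z+1),\ldots,e_v(z+\ell_j)$. These have distinct directions, because $\ell_j\le\delta$. So the degree is a binomial variable $Y$ with mean $D_j$, and
\[ 2\,\mathbb E(Y-D_j)_+=\mathbb E|Y-D_j|\le\sqrt{D_j}. \]
Delete edges at each state until its degree is at most $D_j$. The expected number of edges remaining is at least $|\Omega|(D_j-\sqrt{D_j})/2$. By K\H{o}nig's edge-coloring theorem, some matching $M_j$ contains at least a $1/D_j$ fraction of them. The expected fraction of states that $M_j$ leaves uncovered is thus at most $1/\sqrt{D_j}=p_j/10$.

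\emph{The pedestrians.} Place one pedestrian at each state. There are rounds $1,\ldots,2^J-1$. The \emph{class} of round $i$ is the largest $j$ such that $2^j$ divides $i$, and a round of class $j$ lasts $\ell_j$ ticks. There are $2^{J-j-1}$ rounds of class $j$, and $L$ ticks in all.

At each tick, every pedestrian advances from its state $(v,x)$ to $(v,x+1)$. In addition, suppose that two pedestrians begin a round of class $j$ at the ends of an edge of $M_j$ with delay $a$. At the $a$th tick of the round, they advance past the same edge of $G$ at its two endpoints. They then trade states, each traversing that edge. Thus a pedestrian who begins the round at a covered state traverses exactly one edge during it, and this edge has class $j$. Any other pedestrian traverses no edge, and we say that it \emph{fails} the round.

Each tick permutes $\Omega$. So, given the classes, a uniformly random pedestrian is at a uniformly random state at all times. The states of the form $(v,0)$ make up at most a $1/\delta$ fraction of $\Omega$. With probability at least $1-L/\delta\ge3/4$, our pedestrian ends no tick at such a state. In that case it never wraps around a list of edges, and its trail is monotone.

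The \emph{window} of a round $i$ of class $j$ is the set of rounds $i'$ with $|i'-i|<2^j$. Call a round \emph{spoiled} if it lies in the window of a round that our pedestrian fails. The expected number of spoiled rounds is at most
\[ \sum_{j<J}2^{J-j-1}\cdot\frac{p_j}{10}\cdot2^{j+1}\le\frac{2^J}{10}. \]
With probability at least $3/5$, at most $2^J/4$ rounds are spoiled. Since $3/4+3/5>1$, we may fix the classes and the pedestrian so that this holds and the trail is monotone.

\emph{Erasing loops.} Consider a closed subtrail, and let $I$ be the interval of rounds from its first edge to its last. Between two rounds of equal class there is one of larger class. So $I$ has a unique round $i$ of maximum class, and $I$ lies in the window of $i$. An edge traversed in round $i$ would have a direction used nowhere else in the subtrail, which is impossible. Hence the pedestrian fails round $i$, and every round in $I$ is spoiled.

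Now erase cycles from the trail in the order in which they are completed. Every erased edge lies in a closed subtrail of the original trail, so it was traversed in a spoiled round. Every unspoiled round contributes an edge. What remains is a monotone path of length at least $2^J-1-2^J/4\ge2^J/4$.
\end{proof}

For upper bounds, we use two simple facts. The altitude of a disjoint union is the maximum altitude of its parts. Also, if $G$ is the edge-disjoint union of $G_1$ and $G_2$, then placing all of $E(G_1)$ before $E(G_2)$ shows that
\begin{equation}\label{eq:sub}
f(G)\le f(G_1)+f(G_2).
\end{equation}

\begin{corollary}
We have $cd\le f(Q_d)\le\ceil{3d/4}$. In particular, Conjecture~\ref{conj:cube} fails for every $d\ge4$.
\end{corollary}
\begin{proof}
The lower bound is Theorem~\ref{thm:cube}. Splitting the directions into two groups shows that $f(Q_{a+b})\le f(Q_a)+f(Q_b)$. Since $f(Q_1)=1$, it suffices to prove that $f(Q_4)\le3$.

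View $Q_4$ as the Cartesian product of two $4$-cycles, with vertex set $\mathbb Z_4^2$. Let $g_1,g_2,g_3,g_4$ be $(1,0),(0,1),(-1,0),(0,-1)$. Let $M_i$ be the perfect matching that joins each vertex $v$ with even coordinate sum to $v+g_i$. Order the edges so that $M_1<M_2<M_3<M_4$. A monotone trail of length $4$ uses one edge from each matching in turn, and it alternates between even and odd vertices. Its displacement is $\pm(g_1-g_2+g_3-g_4)=0$, so it is not a path.
\end{proof}

\section{Dense Graphs}\label{sec:dense}

Calderbank, Chung, and Sturtevant~\cite{CCS} took binary vectors as vertices and ordered the edges lexicographically by the sums of their endpoints. We modify this idea by letting the next coordinate to be compared depend on the outcomes so far. The analysis is the usual recursion for the survival probability of a critical branching process.

\begin{lemma}\label{lem:biclique}
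If $h\ge1$ and $r=2^{4^h-1}$, then $f(K_{r,r})\le8r/(h+2)$.
\end{lemma}
\begin{proof}
A \emph{node} is a binary string of length less than $2h$, and a \emph{word} is a binary string of length $2h$. Let the parts $A$ and $B$ be two copies of the set of functions from nodes to $\mathbb F_2$. Each has $r$ elements. Assign to the edge $ab$ the word $w$ defined by
\[ w_{i+1}=a(w_1\cdots w_i)+b(w_1\cdots w_i)\qquad(0\le i<2h). \]
Order the edges lexicographically by their words, breaking ties arbitrarily.

Let $P$ be a monotone path. For each string $\nu$, the edges of $P$ whose words begin with $\nu$ form a subpath $P_\nu$, possibly empty. Let $\nu$ be a node. Adjacent vertices of $P_{\nu0}$ agree at $\nu$, so all its vertices have the same value $x_\nu$ there. Adjacent vertices of $P_{\nu1}$ disagree at $\nu$, so its vertices in $A$ have a common value $y_\nu$ there, and its vertices in $B$ have the value $y_\nu+1$. When a subpath is empty, we choose the corresponding value arbitrarily. Call $\nu$ an \emph{$A$-node} if $x_\nu=y_\nu$, and a \emph{$B$-node} if $x_\nu=y_\nu+1$.

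Let $w$ be a word beginning with a string $\nu$. The nodes \emph{from $\nu$ to $w$} are the proper prefixes of $w$ that begin with $\nu$. Say that $a\in A$ \emph{fits $w$ from $\nu$} if, for each such node $\mu$, we have $a(\mu)=x_\mu$ when $w$ begins with $\mu0$ and $a(\mu)=y_\mu$ when $w$ begins with $\mu1$. Let $p(\nu,j)$ be the probability that a uniformly random $a\in A$ fits, from $\nu$, some word $w$ with at least $j$ $A$-nodes from $\nu$ to $w$.

We claim that $p(\nu,j)\le2/(j+2)$, by downward induction on the length of $\nu$. This is clear if $j=0$ or if $\nu$ is a word. Otherwise, note that $a(\nu)$, the event for $\nu0$, and the event for $\nu1$ depend on disjoint sets of coordinates. If $\nu$ is a $B$-node, then $a(\nu)$ equals exactly one of $x_\nu$ and $y_\nu$. So $p(\nu,j)$ is the average of $p(\nu0,j)$ and $p(\nu1,j)$, and the claim follows. If $\nu$ is an $A$-node, then $a(\nu)$ equals both values or neither, and
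\[ p(\nu,j)\le\frac12\left(1-\Bigl(1-\frac2{j+1}\Bigr)^2\right)=\frac{2j}{(j+1)^2}\le\frac2{j+2}. \]

If $ab$ is an edge of $P$, then $a$ fits its word from the empty string. By the claim, at most $2r/(h+2)$ vertices of $A$ cover all edges of $P$ whose words have at least $h$ $A$-nodes as prefixes. The same argument applies to $B$ and the $B$-nodes, with $y_\nu+1$ in place of $y_\nu$. Every word has $2h$ proper prefixes, so it is of one of these two kinds. Thus at most $4r/(h+2)$ vertices cover $E(P)$, and each lies on at most two edges of $P$.
\end{proof}

Since $\lg\lg r<2h$ in Lemma~\ref{lem:biclique}, combining it with Theorem~\ref{thm:main} gives a dichotomy.

\begin{corollary}
Let $\mathcal G$ be a class of graphs that is closed under taking subgraphs. If $\mathcal G$ omits some complete bipartite graph, then its members of average degree $d\ge2$ have altitude $\Omega(d/\lg^*d)$. Otherwise, for infinitely many $d$, it contains a $d$-regular graph with altitude at most $16d/\lg\lg d$.
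\end{corollary}

In a dense graph, copies of $K_{r,r}$ can absorb nearly all of the edges.

\begin{theorem}\label{thm:dense}
For each $\eps>0$ there exist $\gamma>0$ and $C$ such that every $n$-vertex graph $G$ with maximum degree $\Delta$ satisfies $f(G)\le\eps\Delta+Cn^{1-\gamma}$.
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:biclique}, we may choose $r$ with $f(K_{r,r})\le\eps r/4$. Assume that $\Delta>0$, and let $m=\ceil{4\Delta/r}$. For $i=1,\ldots,m$ in turn, take a maximal family of vertex-disjoint copies of $K_{r,r}$ among the edges not yet used, and let $U_i$ be the set of vertices that it misses. Let $G'$ consist of the edges that are never used. By~\eqref{eq:sub},
\[ f(G)\le m\eps r/4+f(G')\le\eps\Delta+\eps r/4+f(G'). \]

By maximality, each $G'[U_i]$ is $K_{r,r}$-free. Each vertex is covered in at most $\Delta/r\le m/4$ of the families, so each edge of $G'$ lies inside at least half of the sets $U_i$. Hence, for every vertex set $X$, some $U_i$ contains at least half of the edges of $G'[X]$. By the K\H{o}v\'ari--S\'os--Tur\'an theorem~\cite{KST}, a $K_{r,r}$-free graph on $x$ vertices has $O_r(x^{2-1/r})$ edges. So $G'[X]$ has $O_r(|X|^{2-1/r})$ edges for every $X$. It follows that $G'$ is $D$-degenerate for some $D=O_r(n^{1-1/r})$, and so it is a union of $D$ forests. Each forest is a union of two star forests, and a star forest has no path of length $3$. By~\eqref{eq:sub}, $f(G')\le4D$, and the theorem follows with $\gamma=1/r$.
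\end{proof}

\begin{corollary}
Suppose that $np\to\infty$. If $p\le n^{-\eps}$ for some fixed $\eps>0$, then $f(G(n,p))=\Omega(np)$ with probability tending to $1$. If $p=n^{-o(1)}$, then $f(G(n,p))=o(np)$ with probability tending to $1$.
\end{corollary}
\begin{proof}
The first statement is Corollary~\ref{cor:sparse}. In the second case, the maximum degree is at most $2np$ with probability tending to $1$, and $n^{1-\gamma}=o(np)$ for every fixed $\gamma>0$. Apply Theorem~\ref{thm:dense}.
\end{proof}

We have not optimized the constants or the rate of decay in Lemma~\ref{lem:biclique}. The factor $\lg^*d$ in Theorem~\ref{thm:main} comes only from the resets, each of which allows $t$ more loops at every vertex. We conjecture that it can be removed, so that every $K_{t,t}$-free graph of average degree $d$ has altitude $\Omega_t(d)$.

\end{document}
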